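\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ex}{\mathrm e}
\newcommand{\ind}{\mathbf 1}
\newcommand{\MM}{\mathfrak M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Pointwise ergodic theorems along layered polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_k$ be integer polynomials such that the pairwise differences of $0,P_1,\ldots,P_k$ are nonconstant and have $k$ different degrees. We prove that the multiple ergodic averages along $P_1,\ldots,P_k$ converge almost everywhere in every invertible measure-preserving system. This settles the Furstenberg--Bergelson--Leibman conjecture for one transformation and a class which contains the polynomials with distinct degrees, as well as families of any length whose degrees are all equal. The proof rests on an inverse theorem, obtained by degree lowering in the presence of variable modulations, and on a maximal inequality, obtained by an entropy argument.
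\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$, let $P_1,\ldots,P_k\in\Z[t]$, and set
\begin{equation}\label{avg}
A_N(f_1,\ldots,f_k)(x)=\frac1N\sum_{1\le t\le N}f_1(T^{P_1(t)}x)\cdots f_k(T^{P_k(t)}x).
\end{equation}
For bounded functions these averages converge in $L^2$, by work of Host and Kra \cite{HK} and Leibman \cite{L}. The Furstenberg--Bergelson--Leibman conjecture \cite{Be,BL} predicts that they also converge almost everywhere; see the surveys \cite{Ku,M}.

Bourgain proved this for one polynomial \cite{B1} and for two linear polynomials \cite{B2}. Longer averages have been treated under hypotheses on the system: see Derrien and Lesigne \cite{DL} for K-systems, and for linear polynomials see Huang, Shao and Ye \cite{HSY} for distal systems and the recent preprint \cite{O} for mixing systems. The latter also records, from a companion paper, the case of three linear polynomials in any system.

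In another direction, Krause, Mirek and Tao \cite{KMT} combined the circle method with the inverse theorems of Peluse and Prendiville \cite{PP} and Peluse \cite{P} to treat the pair $t,P(t)$ with $\deg P\ge2$. This led to the following result, which holds more generally for commuting transformations.

\begin{theorem}[Kosz, Mirek, Peluse, Wan and Wright \cite{K5}]\label{K5thm}
If $P_1,\ldots,P_k$ have distinct positive degrees, then the averages \eqref{avg} converge almost everywhere for all bounded $f_1,\ldots,f_k$.
\end{theorem}

Our purpose is to allow repeated degrees. The degree of a difference is an ultrametric, so the differences of $k+1$ polynomials have at most $k$ different degrees. We treat all families which attain this bound.

\begin{definition}
A finite family $(P_v)_{v\in V}$ in $\Z[t]$ is \emph{layered} if the differences $P_v-P_w$, $v\ne w$, are nonconstant and their degrees take $|V|-1$ different values.
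\end{definition}

\begin{theorem}\label{main}
Put $P_0=0$ and suppose that $(P_0,P_1,\ldots,P_k)$ is layered. If $f_i\in L^{p_i}(X)$ with $\sum_i1/p_i<1$, then the averages \eqref{avg} converge almost everywhere.
\end{theorem}

Besides the polynomials with distinct degrees, Theorem \ref{main} covers for instance
\[
(t^k,\ t^k+t,\ \ldots,\ t^k+t^{k-1})\qquad\text{and}\qquad(t,\ t^3,\ t^3+t^2).
\]
We know of no earlier pointwise theorem for these averages in general systems. The polynomials $P_1,\ldots,P_k$ are linearly independent modulo constants, so when $T$ is totally ergodic the limit is $\prod_i\int f_i\,d\mu$ by \cite{FK}.

The first ingredient is an inverse theorem. It does not follow from \cite{P} by a change of variables: subtracting any one member of $0,t,t^3,t^3+t^2$ from the others leaves two cubics.

\begin{theorem}[Inverse theorem, informal version]\label{inv-inf}
If a form along a layered family has size at least $\delta$ at scale $N$, then each of its functions correlates, at level $\delta^{O(1)}$, with a rational character of denominator $\delta^{-O(1)}$ times a slowly varying function.
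\end{theorem}

We prove this by the degree-lowering method of \cite{PP,P}, run over $\Z$ and $\R$ at once as in \cite{K5}; over $\R$ the distinct-degree case is due to Krause, Mirek, Peluse and Wright \cite{KMPW}. Two polynomials with the same leading term produce a frequency which changes from point to point. Frequencies that depend on a frozen coordinate occur in \cite{CDR,PPS,K5}. Ours move with the averaging variable, and we need a second degree-lowering argument for the frequencies themselves.

As in \cite{KMT}, the inverse theorem lets us replace \eqref{avg} by a model in which $t$ splits into a real variable and an independent residue $r$. The second ingredient says that cancellation in $r$ survives a supremum over all scales.

\begin{theorem}[Maximal inequality, informal version]\label{max-inf}
Let $F_i(y,a)$, with $y$ real and $a\in\Z/W\Z$, take values in $[-1,1]$. Suppose that $\E_a|\E_r\prod_iF_i(y_i,a+P_i(r))|\le\kappa$ for all $y_1,\ldots,y_k$. Then, uniformly in $W$,
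\[
\E_{u,a}\sup_n\Big|\E_r\,\E_{0\le t\le2^n}\prod_iF_i(u+P_i(t),a+P_i(r))\Big|\lesssim\kappa^c.
\]
\end{theorem}

For distinct degrees each $F_i$ is averaged separately. Here products of several $F_i$ are averaged, and one must rule out that different residues $a$ fluctuate at different scales. We do so by adapting the sampling and entropy argument of Katz and Trevisan \cite{KT} for locally decodable codes.

We do not settle the full conjecture. Families such as $(t^2,2t^2+t)$ are not layered, and we say nothing about several commuting transformations.

\section{Structure of the paper}

Section \ref{s:not} fixes notation, and Section \ref{s:pre} derives the control by Gowers norms that we need from a theorem of Kravitz, Kuca and Leng. Theorem \ref{inv-inf} is proved in Section \ref{s:inv}. Theorem \ref{max-inf} and a jump inequality are proved in Section \ref{s:max}. In Section \ref{s:end} we deduce Theorem \ref{main}.

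\section{Some notation and basic tools}\label{s:not}

\subsection{Basic notation}
Constant terms can be absorbed into the functions, so we assume that $P_i(0)=0$. We write $\ex(x)=e^{2\pi ix}$ and $[K]=\{1,\ldots,K\}$. The letter $\K$ denotes $\Z$ or $\R$, with counting or Lebesgue measure $dt$. A \emph{progression} is an arithmetic progression if $\K=\Z$ and an interval if $\K=\R$, and $J$ always denotes a progression in $(0,N]$.

We work on $\G=\K/M\Z$, where $M=M_0!$ and $M_0$ is large in terms of the scales in use. Averages and $L^p$ norms on $\G$ are normalised. Implied constants, and constants $c,C>0$ which may change from line to line, depend only on the polynomials. They never depend on $M$.

We fix a real even Schwartz function $\varphi$ with $\ind_{[-1/2,1/2]}\le\widehat\varphi\le\ind_{[-1,1]}$, and put $\varphi_R=R^{-1}\varphi(\cdot/R)$.

\subsection{Major arcs}
In Sections \ref{s:pre} and \ref{s:inv} we have $0<\delta\le1/2$, and we assume $N\ge\delta^{-C}$ whenever $\delta$ appears in a hypothesis. A quantity is \emph{large} if its modulus is at least $\delta^{O(1)}$, and \emph{many} means a large proportion.

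If $\K=\Z$, let $\MM_e(R)$ be the set of real $\xi$ with $\|q\xi\|_{\R/\Z}\le RN^{-e}$ for some $1\le q\le R$. If $\K=\R$, let $\MM_e(R)=[-RN^{-e},RN^{-e}]$. We call $\xi$ \emph{$e$-major} if $\xi\in\MM_e(\delta^{-O(1)})$. A sum of $O(1)$ such numbers is $e$-major. For $0<\eta\le1$, the set $\MM_e(R)$ is covered (modulo $1$ if $\K=\Z$) by $O(R^3/\eta)$ intervals of length $\eta N^{-e}$.

We use the following standard forms of the estimates of Weyl and van der Corput; see \cite{GT,KMPW,SW}.
\begin{enumerate}
\item[(W1)] If $Q_i\in\Z[t]$ have distinct positive degrees and $N^{-1}\int_J\ex(\sum_i\xi_iQ_i(t))\,dt$ is large, then each $\xi_i$ is $\deg Q_i$-major.
\item[(W2)] If $b$ is a fixed nonzero integer and $\E_{h\in[-N,N]^e}\ex(b\xi h_1\cdots h_e)$ is large, then $\xi$ is $e$-major.
\item[(W3)] If $p\in\Z[x,y]$ is nonconstant, of bounded degree, with coefficients at most $L$ in size, and $\theta$ has denominator $q$, then $|\E_{x,y\in\Z/q\Z}\ex(\theta p(x,y))|\lesssim(L/q)^c$.
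\end{enumerate}

\subsection{Layered families}
We call the indices $v\in V$ \emph{vertices}. The \emph{distance} between $v$ and $w$ is $\deg(P_v-P_w)$, and $d(v)$ is the least distance from $v$ to another vertex. Having distance at most $d$ is an equivalence relation. A family with nonconstant differences is layered exactly when the number of classes drops by at most one each time $d$ increases by one. Hence subfamilies of a layered family are layered. Also, if $|V|\ge2$, there is a unique \emph{closest pair}, and every other pair is strictly further apart.

\subsection{Cells and Gowers norms}
If $\K=\Z$, a \emph{cell} is a translate of $\beta[H]$. If $\K=\R$, it is an interval of length $H$, and $\beta=1$. It has \emph{degree $d$} if $\beta\le\delta^{-O(1)}$ and $\delta^{O(1)}N^d\le\beta H\le N^d$. A \emph{tiling} is a partition of $\G$ into cells, obtained by cutting $\G$ into intervals of length $\beta H$ and then, if $\K=\Z$, into residue classes modulo $\beta$. An average over all translates of a cell is an average over tilings.

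Put $\Delta_hf=f(\cdot+h)\bar f$ and $\partial_h\xi=\xi(\cdot+h)-\xi$, and iterate these for $m=(m_1,\ldots,m_s)$. We write $|m|=m_1+\cdots+m_s$, and $\mathcal C$ for complex conjugation. For a cell $I$ let $B=I-I$ and
\[
\|f\|_{U^s(I)}^{2^s}=\E_{y\in I}\E_{m\in B^s}\Delta_m(f\ind_I)(y).
\]
By Plancherel's theorem, $\|f\|_{U^2(I)}^4\lesssim\sup_\psi|\E_{y\in I}f(y)\ex(-\psi y)|^2$ for $1$-bounded $f$. If $f$ is supported in $I$, $y\in I$, and each $b_a$ is $1$-bounded and independent of $m_a$, then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{gvn}
\Big|\E_{m\in B^s}f(y+|m|)\prod_{a\le s}b_a(m)\Big|\lesssim\|f\|_{U^s(I)}.
\end{equation}

\section{Some preliminaries}\label{s:pre}

\subsection{Control by Gowers norms}
We quote the main theorem of \cite{KKL}, after a translation which puts the controlled function at the origin.

\begin{theorem}[Kravitz, Kuca and Leng]\label{KKL}
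Let $\mathbf P_1,\ldots,\mathbf P_\ell\in\Z^D[t]$ and their pairwise differences be nonconstant. Let $e_i\le e$ be their degrees and $\mathbf b_i$ their leading coefficients. There are $s\ge2$ and $i(1),\ldots,i(s)\in[\ell]$ with the following property. Let $K\ge\delta^{-C}$, let $g_0,\ldots,g_\ell$ be $1$-bounded and supported in a cube of side $O(K^e)$, and suppose that
\[
\Big|\sum_{\mathbf x\in\Z^D}\E_{t\in[K]}\,g_0(\mathbf x)\prod_ig_i(\mathbf x+\mathbf P_i(t))\Big|\ge\delta K^{eD}.
\]
Then $\sum_{\mathbf x}\E_{\mathbf h}\Delta_{\mathbf h}g_0(\mathbf x)\ge\delta^{O(1)}K^{eD}$. Here $\mathbf h_a=(z_a-z_a')\mathbf b_{i(a)}$ for $a\le s$, and the $z_a,z_a'$ are independent uniform integers of size at most $K^{e_{i(a)}}$.
\end{theorem}

We need a version which is uniform in the lower coefficients and tolerates modulations.

\begin{lemma}\label{control}
Let $R_1,\ldots,R_\ell\in\K[t]$ have fixed degrees $e_i\ge d\ge1$, fixed integer leading coefficients $b_i$, and arbitrary lower coefficients. Let $G_i(y,t)=g_i(y)\ex(p_i(y;t))$, where $|g_i|\le1$ and $p_i(y;\cdot)$ is a real polynomial of degree less than $d$. If $|f|\le1$ and
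\[
\Big|\E_yf(y)\frac1N\int_J\prod_iG_i(y+R_i(t),t)\,dt\Big|\ge\delta,
\]
then $\E_I\|f\|_{U^s(I)}^{2^s}$ is large, where $I$ runs over the translates of a cell of degree $d$. The integer $s\ge2$ depends only on the fixed data. The cell depends also on $\delta$, $N$ and the step of $J$.
\end{lemma}

\begin{proof}
Let $\K=\Z$ and $e=\max e_i$. The progression $J$ has length $K\ge\delta N$ and step $q\lesssim1/\delta$. Reparametrise it by $[K]$ and absorb constant terms, so that $R_i$ has leading coefficient $b_iq^{e_i}$ and $p_i(y;t)=\sum_{1\le a<d}p_{i,a}(y)t^a$.

Take a lattice $\Z^D$ with basis vectors $\mathbf u_{i,a}$ $(1\le a\le e_i)$ and $\mathbf w_{i,a}$ $(1\le a<d)$. Let $\pi$ be the homomorphism which kills each $\mathbf w_{i,a}$ and sends $\mathbf u_{i,a}$ to the coefficient of $t^a$ in $R_i$. Put
\[
\mathbf P_i=\sum_at^a\mathbf u_{i,a},\qquad\mathbf P_i'=\mathbf P_i+\sum_at^a\mathbf w_{i,a},\qquad\chi_i(\mathbf x)=\ex\Big(\sum_ap_{i,a}(y+\pi\mathbf x)x_{i,a}\Big),
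\]
where $x_{i,a}$ is the $\mathbf w_{i,a}$-coordinate of $\mathbf x$. If $d=1$, omit $\mathbf P_i'$ and $\chi_i$. Then
\[
G_i(y+\pi\mathbf x+R_i(t),t)=g_i\big(y+\pi(\mathbf x+\mathbf P_i(t))\big)\,\overline{\chi_i(\mathbf x+\mathbf P_i(t))}\,\chi_i(\mathbf x+\mathbf P_i'(t)).
\]
The polynomials $\mathbf P_i,\mathbf P_i'$ depend only on the fixed data, and both have leading coefficient $\mathbf u_{i,e_i}$.

Replace $y$ by $y+\pi\mathbf x$ in the hypothesis and average over $\mathbf x\in[K^e]^D$. For many $y$, Theorem \ref{KKL} applies to $g_0(\mathbf x)=f(y+\pi\mathbf x)\ind_{[K^e]^D}(\mathbf x)$. The sum in its conclusion is nonnegative for every $y$, so its average over $y$ is at least $\delta^{O(1)}K^{eD}$.

Let $\beta=q^e\prod_i|b_i|$, which is a multiple of each $\pi\mathbf u_{i,e_i}$. Shift each $z_a$ so that $\pi\mathbf h_a$ moves by $\beta w_a$, where $w_a\in[H']$. If $\beta H'\approx\delta^CN^d$ with $C$ large, this has a negligible effect on the law of $z_a$ and on the cutoffs to the cube. Now fix $y,\mathbf x,\mathbf h$ and average over $w\in[H']^s$. All factors but one omit some $w_a$. So \eqref{gvn} bounds this average by $O(\|f\|_{U^s(I)})$, where $I$ is a cell of step $\beta$ and length $O(H')$ whose position is uniform when $y$ is. This proves the lemma for $\K=\Z$.

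If $\K=\R$, replace $J$ by a suitable progression of step $1/q$, with $q$ a large integer. Argue in the same way with $\beta=q^{-d}\prod_i|b_i|$, and let $q\to\infty$. The Riemann sums converge because $m\mapsto\E_y\Delta_mf(y)$ is continuous.
\end{proof}

\subsection{Dual--difference interchange}
The next lemma is a form of the interchange in \cite{PP}. For $m^0,m^1\in B^r$ and $\omega\in\{0,1\}^r$, write $m^\omega=(m_a^{\omega_a})_{a\le r}$.

\begin{lemma}\label{inter}
Let $G(y,t)$ and $\phi_m(y)$ be $1$-bounded, and let $\cD(y)=N^{-1}\int_JG(y,t)\,dt$. If $\E_{m\in B^r}\E_y\phi_m(y)\Delta_m\cD(y)$ is large, then for many $(m^0,m^1)$ so is
\begin{equation}\label{derived}
\E_y\frac1N\int_J\prod_{\omega\in\{0,1\}^r}\mathcal C^{r-|\omega|}\big(\phi_{m^\omega}(y)\,G(y+|m^\omega|,t)\big)\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Every factor of $\Delta_m\cD(y)$ other than $\cD(y+|m|)$ omits some $m_a$. Expand $\cD(y+|m|)$ as an integral. For fixed $y$ and $t$, apply the Cauchy--Schwarz inequality once in each $m_a$ to remove the other factors. Then apply H\"older's inequality in $y$ and $t$.
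\end{proof}

\section{The $L^\infty$-inverse theorem}\label{s:inv}

Here is the precise version of Theorem \ref{inv-inf}.

\begin{theorem}[Inverse theorem]\label{inverse}
Let $(P_v)_{v\in V}$ be layered with $|V|\ge2$, and let $f_v$ be $1$-bounded functions on $\G$ such that
\[
\Big|\E_x\frac1N\int_J\prod_vf_v(x+P_v(t))\,dt\Big|\ge\delta.
\]
Then for each $v$ there are a rational $\theta$ with denominator at most $\delta^{-O(1)}$, and a $1$-bounded $\chi$ with $\Lip\chi\le\delta^{-O(1)}N^{-d(v)}$, such that $\E_yf_v(y)\ex(-\theta y)\chi(y)$ is large. If $\K=\R$, then $\theta=0$.
\end{theorem}

\subsection{Degree lowering}
The induction runs over a larger class of forms. Let $Q_1,\ldots,Q_\ell\in\Z[t]$ have distinct positive degrees, all smaller than every distance in $V$. Let $\alpha:[\ell]\to V$, and let $\xi_i:\G\to\R$ be measurable. Set
\[
\Lambda=\E_x\frac1N\int_J\prod_vf_v(x+P_v(t))\prod_i\ex\big(\xi_i(x+P_{\alpha(i)}(t))\,Q_i(t)\big)\,dt.
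\]
We say that the modulation $\xi_i$ \emph{sits at} $\alpha(i)$.

\begin{proposition}\label{mod}
If $|\Lambda|\ge\delta$, then each $\xi_i$ takes a $\deg Q_i$-major value at some point where $f_{\alpha(i)}\ne0$.
\end{proposition}

This conclusion improves itself. Apply it with $f_{\alpha(i)}$ restricted to the set where $\xi_i\notin\MM_{\deg Q_i}(\delta^{-C})$, with $C$ large. It shows that this set contributes less than $\delta/2$ to $\Lambda$. Therefore
\begin{equation}\label{self}
\Lambda\text{ stays large when }f_{\alpha(i)}\text{ is restricted to the set where }\xi_i\text{ is major.}
\end{equation}
In particular, the set where $f_{\alpha(i)}\ne0$ and $\xi_i$ is major has large measure.

\begin{proof}
For $|V|=1$ this is (W1). Otherwise let $\{j,j'\}$ be the closest pair, in either order, and put $Q=P_j-P_{j'}$ and $d=\deg Q$. We induct on $|V|$, and then on the number of modulations sitting at $j$.

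\step1 \emph{Moving data from $j$ to $j'$.} Fix a tiling of degree $d$, and let $\eta=\delta^C$. Split $J$ into $\delta^{-O(1)}$ progressions $J'$ on which $Q$ varies by at most $\eta\beta H$ and, if $\K=\Z$, is constant modulo $\beta$. For all $y$ outside a set of measure $O(\eta)$, the points $y+Q(t)$, $t\in J'$, lie in a single cell.

Suppose that some data in $\Lambda$ depend only on the cell containing $x+P_j(t)$. For $t\in J'$ we may read them instead from the cell containing $x+P_{j'}(t)+Q(t_0)$, where $t_0\in J'$ is fixed. The total error is $O(\eta)$, so for large $C$ the form over some $J'$ is large. The same holds if each cell is first cut into three consecutive pieces.

\step2 \emph{Tame modulations.} Let $\xi_i$ sit at $j$, and let $e=\deg Q_i$. Call $\xi_i$ \emph{tame} if, for some tiling of degree $d$, its values on the part of each cell where $f_j\ne0$ lie in a translate of $\MM_e(\delta^{-O(1)})$. We show that the proposition holds in this case.

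Split that part of each cell into $\delta^{-O(1)}$ sets on which $\xi_i$ varies by at most $\delta^CN^{-e}$ (modulo $1$ if $\K=\Z$). On each set replace $\xi_i$ by one of its values there. This changes $\Lambda$ by $O(\delta^C)$. By pigeonholing we may keep one set in each cell, so that $\xi_i$ is constant on cells.

Move $\xi_i$ to $j'$ by Step 1, and let $f_{j'}$ vanish where the cell being read has $f_j\equiv0$. The new form is large and has fewer modulations at $j$. The inductive hypothesis applies to it and gives the conclusion for the original form.

\step3 \emph{The case where some modulation sits at $j$.} Let $\xi=\xi_i$ be the one with $e=\deg Q_i$ largest. It is enough to prove the conclusion for this $i$. Indeed, \eqref{self} then lets us assume that $\xi$ is tame, and Step 2 deals with the other indices.

Write $\Lambda=\E_y\cD(y)$ with $\cD(y)=N^{-1}\int_JG(y,t)\,dt$, where $y=x+P_j(t)$. By modifying $f_j$ we may assume that $\cD\ge\delta/2$ and $|f_j|=1$ on a set $Y$ of measure at least $\delta/2$, and that $f_j=0$ elsewhere. The set $Y$ lies inside the original set $\{f_j\ne0\}$.

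For $y\in Y$, apply Weyl differencing $e$ times in $t$, with shifts $h\in[-N,N]^e$, and then average over $y$. The vertex $j$ contributes the factor $\ind_Y(y)\ex(b\xi(y)h_1\cdots h_e)$, where $b$ is $e!$ times the leading coefficient of $Q_i$. The other vertices contribute factors as in Lemma \ref{control}, along the polynomials $(P_v-P_j)(t+\omega\cdot h)$. That lemma applies for many $h$, with the same cell. Hence there is a tiling of degree $d$ for which
\[
\E_h\E_I\|\ind_Y\ex(b\xi h_1\cdots h_e)\|_{U^s(I)}^{2^s}
\]
is large. Expanding the norm and using (W2), we obtain the case $r=s$ of the following statement.

\smallskip
$(*_r)$ For many $(y,m)\in\G\times B^r$, the cube $\{y+\omega\cdot m:\omega\in\{0,1\}^r\}$ lies in $Y$ and in a single cell, and $\partial_m\xi(y)$ is $e$-major.
\smallskip

Since $(*_0)$ is what we want, it remains to deduce $(*_r)$ from $(*_{r+1})$. We have $\partial_{(m,m')}\xi(y)=\partial_m\xi(y+m')-\partial_m\xi(y)$. For each $m\in B^r$ and each cell, fix the point $y$ with the most admissible $m'$. This gives sets $U_m$, with large average measure, having two properties. For $y\in U_m$, the $m$-cube at $y$ lies in $Y$ and in one cell. On the part of $U_m$ in any one cell, the values of $\partial_m\xi$ lie in a translate of $\MM_e(\delta^{-O(1)})$.

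As $\cD\ge\delta/2$ on $Y$, Lemma \ref{inter} applies with $\phi_m=\ind_{U_m}$. Each expression \eqref{derived} is a form of the same type as $\Lambda$. Its function at $j$ is supported in $\bigcap_\omega U_{m^\omega}$, and its $i$th modulation is
\[
\sum_\omega(-1)^{r-|\omega|}\xi(y+|m^\omega|)=\sum_\omega(-1)^{r-|\omega|}\partial_{m^\omega}\xi(y)=\partial_{m^1-m^0}\xi(y+|m^0|).
\]
The middle expression shows that this modulation is tame. By Step 2 and \eqref{self}, for many $(m^0,m^1)$ it is $e$-major on a subset of $\bigcap_\omega U_{m^\omega}$ of large measure. For $y$ in that subset, the points $y+|m^\omega|$ lie in $Y$ and in one cell. The last expression therefore gives $(*_r)$.

\step4 \emph{Piecewise characters.} From now on no modulation sits at $j$. A \emph{piecewise character} is a function which, on each cell $I$ of a tiling of degree $d$, equals $c_I\ex(\psi_Iy)$ on a consecutive piece of $I$ and vanishes on the rest. Here $|c_I|\le1$.

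Suppose that $f_j$ is such a function, and apply Step 1. For $t\in J'$, the factor $f_j(y+Q(t))$ becomes a $1$-bounded function of $y$ times $\ex(\psi(y)Q(t))$, where $\psi(y)$ is the frequency of the cell containing $y+Q(t_0)$. This is a large form on $V\setminus\{j\}$ with one more modulation, which sits at $j'$. It is admissible, because $d$ is smaller than all the remaining distances. By induction the proposition holds for the original modulations. By \eqref{self}, the form also stays large when we keep only the cells on which $\psi_I$ is $d$-major.

\step5 \emph{The general case.} It remains to show that $f_j$ can be replaced by a piecewise character. Write $\Lambda=\E_yf_j(y)\cD(y)$ with $\cD(y)=N^{-1}\int_JG(y,t)\,dt$. Then $\E|\cD|^2\ge\delta^2$. By Lemma \ref{control} with $f=\overline{\cD}$, the average $\E_I\|\cD\|_{U^s(I)}$ is large for some tiling of degree $d$. If $s=2$, then $\cD$ has a large Fourier coefficient on many cells, and we are done. So it suffices to pass from $s=r+2$ to $s=r+1$ when $r\ge1$.

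For many pairs $(m,I)$ with $m\in B^r$, there is $\psi_{m,I}$ such that
\begin{equation}\label{good}
\E_{y\in I}\Delta_m(\cD\ind_I)(y)\ex(-\psi_{m,I}y)\quad\text{is large.}
\end{equation}
Call these pairs good. On $I$, let $\phi_m(y)=c_{m,I}\ex(-\psi_{m,I}y)\Delta_m\ind_I(y)$ if $(m,I)$ is good, where the unimodular constant makes the contribution positive. Let $\phi_m=0$ on $I$ otherwise.

In \eqref{derived} the function at $j$ is now a piecewise character, so Step 4 applies. Thus for many $(m^0,m^1,I)$, all the pairs $(m^\omega,I)$ are good and $\sum_\omega(-1)^{r-|\omega|}\psi_{m^\omega,I}$ is $d$-major.

For each of many cells $I$, fix a popular $m^0$. Then for many $m$ the pair $(m,I)$ is good and
\[
\psi_{m,I}=\gamma(m)+\sum_{a\le r}\psi^{(a)}(m),
\]
where $\psi^{(a)}$ is independent of $m_a$ and $\gamma(m)$ is $d$-major. Pigeonhole so that $\gamma(m)$ is constant to within $\delta^CN^{-d}$, which is too little to affect \eqref{good}. Absorb the constant into $\psi^{(1)}$. It follows that
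\[
\E_m\Big|\E_{y\in I}\Delta_m(\cD\ind_I)(y)\prod_a\ex(-\psi^{(a)}(m)y)\Big|^2
\]
is large. Expand the square with variables $y,y'$ and apply \eqref{gvn} in $m$. We find that $\E_{y,y'\in I}\|\Delta_{y-y'}(\cD\ind_I)\|_{U^r(I)}$ is large, and hence so is $\|\cD\|_{U^{r+1}(I)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
We induct on $|V|$. When $|V|=1$ the hypothesis says that $\E f_v$ is large, and we take $\theta=0$ and $\chi=1$. Otherwise label the closest pair so that $j\ne v$.

By Steps 4 and 5, we may replace $f_j$ by a piecewise character with $d$-major frequencies. Pigeonhole the rational parts of these frequencies, expand the residue classes modulo $\beta$ in characters, and smooth the cutoffs. We may then take $f_j(y)=\ex(\theta'y)\chi'(y)$, where $\theta'$ has denominator $\delta^{-O(1)}$, $|\chi'|\le1$ and $\Lip\chi'\le\delta^{-O(1)}N^{-d}$.

Pass to a progression on which $\ex(\theta'Q(t))$ is constant and $Q$ varies by at most $\delta^CN^d$. Then $f_j(\cdot+Q(t_0))$ can be absorbed into $f_{j'}$, and the inductive hypothesis applies. If $j'\ne v$, then neither $f_v$ nor $d(v)$ has changed. If $j'=v$, then $d(v)=d$, and we multiply the resulting test function by $f_j(\cdot+Q(t_0))$.
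\end{proof}

\subsection{Three consequences}
From now on $(P_0,\ldots,P_k)$ is as in Theorem \ref{main}. The first consequence is immediate.

\begin{cor}\label{real}
Let $\K=\R$, and let $(f_v)_{v\in V}$ be $1$-bounded. Suppose that for some $j$ we have $|\E f_j\chi|\le\eta N^{d(j)}\Lip\chi$ for every Lipschitz $\chi$. Then the form in Theorem \ref{inverse} is $O(\eta^c+N^{-c})$.
\end{cor}

\begin{cor}\label{arith}
Let $g_1,\ldots,g_k$ be $1$-bounded on $\Z/W\Z$. Suppose that, for some $j$, the Fourier coefficients of $g_j$ vanish at all fractions with denominator at most $w$. Then $\E_a|\E_r\prod_ig_i(a+P_i(r))|\lesssim w^{-c}$.
\end{cor}

\begin{proof}
Regard the $g_i$ as periodic functions and apply Theorem \ref{inverse}, with $N$ a multiple of $W$ tending to infinity. The function $\chi$ is then almost constant on each period, so $\widehat{g_j}(\theta)\ne0$.
\end{proof}

\begin{cor}\label{compare}
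Let $F_1,\ldots,F_k$ be $1$-bounded on $\R/M\Z$, with $\Lip F_i\le1/R$ and $1\le R\le N^{1/2}$. For every residue class $r$ modulo $q$,
\[
\E_{x\in\Z/M\Z}\Big|\frac1N\sum_{\substack{t\le N\\t\equiv r}}\prod_iF_i(x+P_i(t))-\frac1{qN}\int_0^N\prod_iF_i(x+P_i(t))\,dt\Big|\lesssim R^{-c}.
\]
\end{cor}

\begin{proof}
The difference inside the modulus extends to an $O(1/R)$-Lipschitz function of real $x$, and we may test it against its own conjugate. So it suffices to prove the following, for any layered family, any such functions, and any integer progression $J$ of step $q$ with convex hull $\bar J$:
\[
\E_{x\in\Z/M\Z}\frac1N\sum_{t\in J}\prod_vF_v(x+P_v(t))=\E_{u\in\R/M\Z}\frac1{qN}\int_{\bar J}\prod_vF_v(u+P_v(t))\,dt+O(R^{-c}).
\]
This is clear for $|V|=1$. Otherwise let $j,j',Q,d$ be as before, and put $F_j'=\varphi_{\eta N^d}*F_j$.

Replacing $F_j$ by $F_j'$ changes each side by $O(\eta^c+R^{-c})$. On the right this is Corollary \ref{real}. On the left it follows from Theorem \ref{inverse}. Indeed, the correlation of $F_j-F_j'$ with $\ex(-\theta y)\chi(y)$ over the integers is $O(R^{-1}+\eta N^d\Lip\chi)$ if $\theta=0$. It is $O(q_0(R^{-1}+\Lip\chi))$ if $\theta$ has denominator $q_0>1$.

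Cut $J$ into $O(\eta^{-2})$ consecutive pieces of diameter at most $\eta^2N$. On each piece replace $F_j'(y+Q(t))$ by $F_j'(y+Q(t_0))$, at a total cost of $O(\eta)$, and absorb this factor into $F_{j'}$. By induction the two sides differ by $O(\eta^c+\eta^{-2}R^{-c})$. Take $\eta$ to be a small power of $1/R$.
\end{proof}

\section{Maximal and jump estimates}\label{s:max}

Fix $\lambda\in[1,2]$ and put $N_n=\lambda2^n$. We call $n$ a \emph{scale}, and restrict it to a range $0\le n\le n_1$. No bound will depend on $n_1$.

Let $\A=\Z/W\Z$ for some $W\ge1$. Let $\mathcal K$ be the convex hull of the functions
\[
(a,r)\mapsto\prod_{i=1}^k\sigma_i(a+P_i(r)),\qquad\sigma_i:\A\to\{\pm1\}.
\]
It is closed under multiplication, and it contains the same products with $\sigma_i:\A\to[-1,1]$. For $0\in V\subseteq\{0,\ldots,k\}$ and measurable $F_v:\R/M\Z\to\mathcal K$, define
\[
\cM_n(F)(u)=\frac1{N_n}\int_0^{N_n}\prod_{v\in V}F_v(u+P_v(t))\,dt.
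\]
This is a function of $(a,r)\in\A^2$. The next theorem contains Theorem \ref{max-inf}.

\begin{theorem}[Maximal inequality]\label{maximal}
If $\E_a|\E_r\prod_vF_v(y_v)|\le\kappa$ for all $(y_v)_{v\in V}$, then
\[
\E_{u,a}\max_n|\E_r\cM_n(F)(u)|\lesssim\kappa^c,
\]
uniformly in $W$.
\end{theorem}

The \emph{number of $\epsilon$-jumps} of a sequence $(z_n)$ is the largest number of intervals $(n,n']$, pairwise disjoint, with $|z_{n'}-z_n|>\epsilon$.

\begin{theorem}[Jump inequality]\label{jump}
Let $W=1$ and $0<\epsilon,\tau\le1/2$. For all $u$ outside a set of measure $\tau$, the sequence $\cM_n(F)(u)$ has $O((\epsilon^{-1}\log(1/\tau))^C)$ $\epsilon$-jumps.
\end{theorem}

Both theorems are trivial for $V=\{0\}$, and we prove them by induction on $|V|$. Choose $j\in V$ with $D=\deg P_j$ maximal, and put $d=d(j)$. Let $j'$ be a vertex at distance $d$ from $j$, with $j'=0$ if $d=D$. We shall remove $j$. Let $0<\eta\le1/2$, and let $m$ be a sufficiently large integer.

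\subsection{A stopping time construction}
We use the three dyadic grids formed by the intervals $2^s([0,1)+i+(-1)^s\omega/3)$, for $\omega=0,1,2$. An \emph{$n$-box} is a grid interval of length $2^{nD+c_0}$. Here $c_0$ is chosen so that $|P_v(t)|<2^{nD+c_0}/7$ for $0\le t\le N_n$.

The scale $n$ is \emph{interior} at $u$ if the $2^{nD+c_0}/7$-neighbourhood of $u$ lies in one $n$-box. For given $u$ and $n$, this fails in at most one of the three grids.

Fix a grid. Let $H_n$ be the conditional expectation of $F_j$ on the grid intervals of length $2^{nd-m}$, which we call \emph{$n$-atoms}. The \emph{roots} of generation $1$ are the $n_1$-boxes. Let $R$ be a root of generation $\gamma$ and scale $n_R$. Its \emph{stopping boxes} are the maximal $n$-boxes $S\subseteq R$ for which either $n=m$, or $n>m$ and
\[
\E_{y\in S}\E_{a,r}|H_{n-1}-H_{n_R}|^2>\eta.
\]
They partition $R$. The boxes in $R$ which strictly contain a stopping box are \emph{regular} of generation $\gamma$. The $(n-1)$-boxes inside the stopping $n$-boxes with $n>m$ are the roots of generation $\gamma+1$.

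Let $\mathcal P_\gamma$ be the partition which divides each root of generation $\gamma$ into atoms of its own scale. Let $\mathcal P_\gamma^*$ do the same for the stopping boxes. Both use $m$-atoms elsewhere. Let $G_\gamma$ and $G_\gamma^*$ be the corresponding conditional expectations of $F_j$. The partitions $\mathcal P_1,\mathcal P_1^*,\mathcal P_2,\ldots$ are successively finer.

A stopping box other than $R$ has a parent which did not stop, and a regular box is a union of stopping boxes. Hence
\begin{equation}\label{small}
\E_{y\in S}\E_{a,r}|G_\gamma^*-G_\gamma|^2\le2^D\eta\quad\text{for every regular }S\text{ of generation }\gamma.
\end{equation}
By orthogonality of martingale differences, the roots lying $g$ generations below a root $R$ have total length at most $|R|/(g\eta)$. Iterating this with $g=\lceil2/\eta\rceil$ gives
\begin{equation}\label{pack}
\PP_u(u\text{ lies in more than }K\text{ roots})\lesssim2^{-K\eta/3}.
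\end{equation}

Call $n$ \emph{exceptional} at $u$ in any of three cases: $n\le m$; the $n$-box containing $u$ is a stopping box; or $n$ is within $2m$ of the scale of a root containing $u$. If $u$ lies in at most $K$ roots, there are $O(Km)$ exceptional scales. They do not depend on $(a,r)$.

\subsection{Removing a vertex}
Let $F^\gamma$ be the family on $V\setminus\{j\}$ in which $F_{j'}$ is replaced by $F_{j'}G_\gamma$. Let $E_n$ denote $\cM_n(F)$ with $F_j$ replaced by $F_j-H_n$.

\begin{lemma}\label{prune}
Let $n$ be interior and not exceptional at $u$. Let $S\ni u$ be the $n$-box, which is then regular of some generation $\gamma$. For every $(a,r)$,
\begin{equation}\label{approx}
|\cM_n(F)(u)-\cM_n(F^\gamma)(u)|\lesssim|E_n(u)|+\big(\E_S|G_\gamma^*-G_\gamma|^2\big)^{1/(2D)}+2^{-m/D}.
\end{equation}
Moreover, for every $(a,r)$,
\begin{equation}\label{high}
\sum_{n>m}\E_u|E_n(u)|^2\lesssim2^{-cm}.
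\end{equation}
\end{lemma}

\begin{proof}
The sublevel bound $|\{t:P_j(t)\in E\}|\lesssim|E|^{1/D}$ shows that
\begin{equation}\label{sub}
\frac1{N_n}\int_0^{N_n}g(u+P_j(t))\,dt\lesssim(\E_Sg)^{1/D}\qquad(0\le g\le2).
\end{equation}
On $S$, the function $H_n-G_\gamma$ is a conditional expectation of $G_\gamma^*-G_\gamma$. So replacing $F_j$ first by $H_n$ and then by $G_\gamma$ costs the first two terms in \eqref{approx}.

Next we replace $G_\gamma(u+P_j(t))$ by $G_\gamma(u+P_{j'}(t))$. Let $R\supseteq S$ be the root, so that $n_R-n>2m$. If $d=D$, then $S$ lies in one $n_R$-atom and nothing changes. If $d<D$, the value changes only when $u+P_j(t)$ is within $O(2^{nd})$ of an endpoint of an $n_R$-atom. Such points have density $O(2^{-n}+2^{m-(n_R-n)d})=O(2^{-m})$ in $S$. Now \eqref{sub} gives \eqref{approx}.

For \eqref{high} we interpolate a smoothing bound with an $L^p$-improving bound, as in the proof of the Sobolev inequality in \cite{KMPW}. Fix $(a,r)$ and an arbitrary $n$-box $S$. Let $\mathsf E_s$ denote conditional expectation on the grid intervals of length $2^s$. Consider the linear map which sends $g$ to $\cM_n$ with $F_j$ replaced by $g-\mathsf E_{nd-l}g$.

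With normalised measures, it maps $L^\infty(3S)$ to $L^2(S)$ with norm $O(2^{-cl}+2^{-cn})$. This follows from Corollary \ref{real}, applied to the periodic extensions of the functions from four consecutive $n$-boxes covering $3S$. It also maps $L^p(3S)$ to $L^2(S)$ boundedly for some $p<2$. This follows from Young's inequality, because by the sublevel bound the law of $P_j(t)$ has a density in $L^{1+c}$.

Interpolating and summing over $S$, we see that the map has norm $O(2^{-cl}+2^{-cn})$ on $L^2(\R/M\Z)$. Decomposing $F_j-H_n$ into martingale differences gives
\[
\|E_n\|_2\lesssim\sum_{m\le l<n}2^{-cl}\|(\mathsf E_{nd-l-1}-\mathsf E_{nd-l})F_j\|_2+2^{-cn}.
\]
Square, sum over $n$, and use orthogonality.
\end{proof}

\subsection{The entropy argument}
The bound \eqref{small} holds on average over $a$, and we need it for most $a$ at all scales at once. For $0<\epsilon\le1/2$, call a regular box $S$ of generation $\gamma$ \emph{bad for $a$} if $\E_r\E_S|G_\gamma^*-G_\gamma|^2>\epsilon$. Let $\mathcal B_\gamma(u)$ be the set of $a$ for which $u$ lies in such a box, and let $\beta_\gamma(u)$ be its density in $\A$.

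\begin{proposition}\label{entropy}
We have $\sum_\gamma\E_u\beta_\gamma(u)\lesssim\epsilon^{-C}\eta^c$.
\end{proposition}

\begin{proof}
\step1 \emph{Two moments.} Let $\mathcal S_a$ be the family of maximal boxes of generation $\gamma$ that are bad for $a$. Then $\beta_\gamma=\E_a\sum_{S\in\mathcal S_a}\ind_S$. For any interval $S$,
\[
\E_{a'}\sum_{S'\in\mathcal S_{a'},\,S'\subseteq S}|S'|\le\frac1\epsilon\int_S\E_{a,r}|G_\gamma^*-G_\gamma|^2.
\]
Take $S$ to be the whole circle and sum over $\gamma$. This gives $\sum_\gamma\E\beta_\gamma\le1/\epsilon$.

Now take $S\in\mathcal S_a$ and use \eqref{small}. Since two boxes which meet are nested, we get $\E\beta_\gamma^2\le2^{D+1}(\eta/\epsilon)\E\beta_\gamma$, as in Garsia's lemma for increasing processes. By H\"older's inequality, for $0<c\le1$,
\begin{equation}\label{moment}
\sum_\gamma\E\beta_\gamma^{1+c}\lesssim\epsilon^{-2}\eta^c.
\end{equation}

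\step2 \emph{A random sample.} Let $L\ge1$ be an integer and $D_0=\max_{i\le k}\deg P_i$. Let $\mathcal Q$ be the set of $p\in\Z[x,y]$ of degree at most $D_0$, with no constant term, and with coefficients at most $CL^{D_0}$ in size. We choose $C$ so that $P_i(x+ly)\in\mathcal Q$ for all $i\in[k]$ and $l\in[L]$. Then $|\mathcal Q+\mathcal Q|\lesssim|\mathcal Q|\lesssim L^{O(1)}$.

Choose $a_0,r_0,h\in\A$ independently and uniformly, and put $a_p=a_0+p(r_0,h)$. Independently, form $\mathcal V\subseteq[k]\times(\mathcal Q+\mathcal Q)$ by keeping each element with probability $L^{-1/k}$. Say that $(p,l)\in\mathcal Q\times[L]$ \emph{survives} if all $k$ elements $(i,p+P_i(x+ly))$ lie in $\mathcal V$. For fixed $p$ these $L$ events are independent, and each has probability $1/L$.

\step3 \emph{The entropy bound.} Fix the sample. Since $F_j(y)\in\mathcal K$, we may write $F_j(y)(a,r)=\E\prod_i\sigma_i(a+P_i(r))$ for random sign functions $\sigma_i$ whose law depends measurably on $y$. With $y$ uniform, let $Z$ be the random vector of the $|\mathcal V|$ signs $\sigma_i(a_p)$, $(i,p)\in\mathcal V$.

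Let $\Theta_\gamma(y)$ be the $\ell^1$ distance between the conditional laws of $Z$ given $\mathcal P_\gamma^*$ and given $\mathcal P_\gamma$. Write $\mathbf H$ for Shannon entropy. Pinsker's inequality and telescoping give
\begin{equation}\label{pinsker}
\sum_\gamma\E_y\Theta_\gamma^2\le2\sum_\gamma\big(\mathbf H(Z\mid\mathcal P_\gamma)-\mathbf H(Z\mid\mathcal P_\gamma^*)\big)\le2|\mathcal V|.
\end{equation}
If $(p,l)$ survives, then $F_j(y)(a_p,r_0+lh)$ is the expectation, given $y$, of a product of $k$ coordinates of $Z$. Therefore
\begin{equation}\label{dom}
|G_\gamma^*(y)-G_\gamma(y)|(a_p,r_0+lh)\le\Theta_\gamma(y).
\end{equation}

\step4 \emph{Counting.} Fix $u$ and $\gamma$, and write $\mathcal B=\mathcal B_\gamma(u)$ and $\beta=\beta_\gamma(u)$. For $a\in\mathcal B$ choose a bad box $S_a\ni u$. The quantity $\E_{S_a}|G_\gamma^*-G_\gamma|^2(a,r)$ is at most $4$, so it exceeds $\epsilon/2$ for a proportion at least $\epsilon/8$ of all $r$.

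Let $X_p$ be the event that $a_p\in\mathcal B$ and that this quantity exceeds $\epsilon/2$ at $(a_p,r_0+lh)$ for some surviving $(p,l)$. Each pair $(a_p,r_0+lh)$ is uniform in $\A^2$, and $1-(1-1/L)^g\ge g/(2L)$ for $0\le g\le L$. Hence $\PP(X_p)\ge\epsilon\beta/16$.

For $p\ne p'$, expand $\ind_{\mathcal B}$ in a Fourier series. Treat the denominators up to $\beta^{-1/4}$ trivially and the others by (W3). This gives
\[
\PP(X_p\cap X_{p'})\le\PP(a_p,a_{p'}\in\mathcal B)\lesssim\beta^{3/2}+L^C\beta^{1+c}.
\]
By inclusion--exclusion,
\[
\PP\Big(\bigcup_{p\in\mathcal Q}X_p\Big)\ge|\mathcal Q|\epsilon\beta/16-O(L^C\beta^{1+c}).
\]
On this union, \eqref{dom} shows that the dyadic maximal function of $\Theta_\gamma^2$ exceeds $\epsilon/2$ at $u$. Average over $u$ and sum over $\gamma$. By the weak $(1,1)$ inequality and \eqref{pinsker}, the left side then totals $O(\epsilon^{-1}\E|\mathcal V|)=O(\epsilon^{-1}L^{-1/k}|\mathcal Q|)$. Together with \eqref{moment}, this gives
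\[
\sum_\gamma\E\beta_\gamma\lesssim\epsilon^{-2}L^{-1/k}+\epsilon^{-3}L^C\eta^c.
\]
Take $L$ to be about a small power of $1/\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{maximal}}
Carry out the construction in all three grids, and let $K\ge1$. Discard the pairs $(u,a)$ for which, in some grid, $u$ lies in more than $K$ roots, or $a\in\bigcup_\gamma\mathcal B_\gamma(u)$, or $\max_{n>m}\E_r|E_n(u)|>\epsilon$. By \eqref{pack}, Proposition \ref{entropy} and \eqref{high}, they have measure
\[
O(2^{-K\eta/3}+\epsilon^{-C}\eta^c+\epsilon^{-2}2^{-cm}).
\]

For the remaining pairs, each scale $n$ is interior in some grid. Either it is exceptional there, or by \eqref{approx} we have $\E_r\cM_n(F)=\E_r\cM_n(F^\gamma)+O(\epsilon^{1/(2D)}+2^{-m/D})$ for some $\gamma\le K$.

The exceptional scales do not depend on $a$, and $\E_a|\E_r\cM_n(F)(u)|\le\kappa$ for every $u$ and $n$. So they contribute $O(Km\kappa)$. Each value of $G_\gamma$ is an average of values of $F_j$, so each $F^\gamma$ satisfies the hypothesis of the theorem. By induction these families contribute $O(K\kappa^c)$.

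Take $\eta=\epsilon^{C'}$, $m\approx C'\log(1/\epsilon)$ and $K\approx\eta^{-2}$, with $C'$ large. The total is $O(\epsilon^c+\epsilon^{-C}\kappa^c)$. Finally let $\epsilon$ be a small power of $\kappa$. \qed

\subsection{Proof of Theorem \ref{jump}}
Since $W=1$, the middle term in \eqref{approx} is $O(\eta^{1/(2D)})$ by \eqref{small}. Take $\eta=(c\epsilon)^{2D}$, $m\approx C\log(1/(\epsilon\tau))$ and $K\approx C\eta^{-1}\log(1/\tau)$. Outside a set of measure $\tau/2$, in every grid, the point $u$ lies in at most $K$ roots and the left side of \eqref{approx} is at most $\epsilon/4$.

The two endpoints of any jump are both interior in some grid. In each grid, only $O(Km)$ such jumps have an exceptional endpoint or have endpoints in different generations. Each of the others is an $\epsilon/2$-jump of $\cM_n(F^\gamma)(u)$ for some $\gamma\le K$. Apply the inductive hypothesis to these $3K$ families, with $\epsilon/2$ and $\tau/(6K)$. \qed

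\section{The implication Theorems \ref{inverse}, \ref{maximal} and \ref{jump} $\Longrightarrow$ Theorem \ref{main}}\label{s:end}

The passage to a real and an arithmetic variable, and the separation of small and large scales, follow \cite{KMT}. Until Step 5 we work with $f_i:\Z/M\Z\to[-1,1]$ and the shift, and we keep $N_n=\lambda2^n$.

\step1 \emph{The model operators.} For a finite symmetric set $\Sigma\subset\mathbb Q/\Z$ and $R\ge1$, define the real-valued function
\[
f^{\Sigma,R}(u,a)=\sum_{\theta\in\Sigma}\sum_{x\in\Z}f(x)\varphi_R(u-x)\ex(\theta(a-x)),\qquad(u,a)\in\R/M\Z\times\Z/M\Z.
\]
On the diagonal, $f^{\Sigma,R}(x,x)=\Pi_{\Sigma,R}f(x)$, where $\Pi_{\Sigma,R}$ has multiplier $\sum_{\theta\in\Sigma}\widehat\varphi(R(\xi-\theta))$. For functions $F_i$ of $(u,a)$, put
\[
\mathcal A_n(F)(u,a)=\E_{r\in\Z/M\Z}\frac1{N_n}\int_0^{N_n}\prod_{i=1}^kF_i(u+P_i(t),a+P_i(r))\,dt.
\]
Let $l$ be large. Put $W_l=(2^l)!$, $\Sigma_l=W_l^{-1}\Z/\Z$ and $R_l=W_l^{C_1}$, where the constant $C_1$ is chosen last. Our model for $A_{N_n}$ is
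\[
B_n^l(x)=\mathcal A_n(f^{\Sigma_l,R_l})(x,x).
\]
For $R\ge W_l$, the function $f^{\Sigma_l,R}$ is $O(1)$, is $O(1/R)$-Lipschitz in $u$, and has period $W_l$ in $a$.

Let $\mathsf P_l$ average the variable $a$ over its class modulo $W_l$. Then $\mathsf P_lf^{\Sigma,R}=f^{\Sigma_l,R}$ whenever $\Sigma\supseteq\Sigma_l$. Telescoping, and using Corollary \ref{arith} and Theorem \ref{maximal}, we get
\begin{equation}\label{star}
\E_{u,a}\max_n|\mathcal A_n(F)-\mathcal A_n(\mathsf P_lF)|\lesssim2^{-cl}
\end{equation}
for all real $1$-bounded $F_i$.

Let $\mathcal N_l=\{n:R_l^2\le N_n<R_{l+1}^2\}$. It has at most $4^l$ elements. We shall prove
\begin{align}
\E_x\max_{n:\,N_n\ge R_{l+1}^2}|B_n^{l+1}-B_n^l|&\lesssim2^{-cl},\label{large}\\
\E_x\max_{n\in\mathcal N_l}|A_{N_n}-B_n^l|&\lesssim2^{-cl}.\label{smallsc}
\end{align}

\step2 \emph{Large scales.} Suppose that $Z(u,a)$ has period $W$ in $a$ and is $O(1/R)$-Lipschitz in $u$. Then $\E_xZ(x,x)=\E_{u,a}Z+O(W/R)$. We apply this to maxima over $n$, and compare both terms in \eqref{large} with $\mathcal A_n(f^{\Sigma_l,R_{l+1}})(x,x)$.

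For $B_n^{l+1}$, the difference is controlled by \eqref{star}. For $B_n^l$, note that $f_j^{\Sigma_l,R_l}-f_j^{\Sigma_l,R_{l+1}}$ is annihilated by convolution in $u$ with $\varphi_{2R_{l+1}}$. Its correlation with any $\chi$ is therefore $O(R_{l+1}\Lip\chi)$. By Corollary \ref{real}, applied for each $(a,r)$, the difference at scale $n$ has $L^1$ norm $O(N_n^{-c})$. Summing over $n$ proves \eqref{large}.

\step3 \emph{Small scales: approximation.} Let $L=2^{C_2l}$ and $\rho=1/(4C_2)$, and let $p$ be a large even integer. We use the multiplier theorem of Ionescu and Wainger \cite[Theorem 1.5]{IW}. It provides a symmetric set $\Sigma'$ of fractions with denominators at most $e^{L^\rho}$, containing all fractions with denominator at most $L$, such that
\[
\|\Pi_{\Sigma',R}\|_{p\to p}\lesssim_{p,\rho}(\log L)^{2/\rho}\qquad\text{for }R\ge e^{L^{2\rho}}.
\]
Put $\Sigma=\Sigma'\cup\Sigma_l$, $R=R_l$ and $\Pi=\Pi_{\Sigma,R}$. All denominators in $\Sigma$ are at most $W_l$. Since $\Pi=\Pi_{\Sigma',R}+\Pi_{\Sigma_l,R}-\Pi_{\Sigma',R}\Pi_{\Sigma_l,R/2}$, we have $\|\Pi f_i\|_p\lesssim l^C$.

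We claim that for $n\in\mathcal N_l$,
\begin{equation}\label{minor}
\|A_{N_n}(f_1,\ldots,f_k)-A_{N_n}(\Pi f_1,\ldots,\Pi f_k)\|_1\lesssim L^{-\epsilon_1},
\end{equation}
where $\epsilon_1>0$ depends only on the polynomials. By telescoping, it suffices to treat an average in which the $j$th function is $f_j-\Pi f_j$ and each of the others is $f_i$ or $\Pi f_i$. Truncate all of them at height $L^{\epsilon_1}$. If $p$ is large, the tails have $L^k$ norm $O(L^{-1})$, and their contribution is acceptable by H\"older's inequality.

Suppose the truncated average had norm at least $L^{-\epsilon_1}$. We apply Theorem \ref{inverse} with $\delta=L^{-(k+1)\epsilon_1}$. For small $\epsilon_1$, it shows that $f_j-\Pi f_j$ has correlation $\gtrsim L^{-1/2}$ with some $\ex(-\theta y)\chi(y)$, where $\theta\in\Sigma'$ and $\Lip\chi\le L/N_n$. But the Fourier transform of $f_j-\Pi f_j$ vanishes within $1/(2R)$ of $\theta$. So this correlation is $O(l^CR\Lip\chi)=O(l^CL/R)$, a contradiction. This proves \eqref{minor}. We fix $C_2=3/\epsilon_1$, so that the right side of \eqref{minor} is $8^{-l}$.

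Put $F_i=f_i^{\Sigma,R}$. Each $\Pi f_i$ is a sum of at most $W_l^2$ characters $\ex(\theta x)$, multiplied by $O(1)$-bounded and $O(1/R)$-Lipschitz functions. Expand these sums, split $t$ into at most $W_l^k$ residue classes, and apply Corollary \ref{compare}. We obtain
\[
\E_x|A_{N_n}(\Pi f_1,\ldots,\Pi f_k)(x)-\mathcal A_n(F)(x,x)|\lesssim W_l^{3k}R^{-c}\lesssim8^{-l}.
\]
Both errors may be summed over $\mathcal N_l$. Thus \eqref{smallsc} reduces to
\begin{equation}\label{goal}
\E_x\max_{n\in\mathcal N_l}|Z_n(x,x)|\lesssim2^{-cl},\qquad Z_n=\mathcal A_n(F)-\mathcal A_n(\mathsf P_lF).
\end{equation}

\step4 \emph{Small scales: conclusion.} Let $Z$ be one of the $F_i$, or a linear combination of the $Z_n$, and let $q\le p$ be even. Then $Z^q$ is a sum of characters $\ex(\theta a+\xi u)$, where $\theta$ has denominator at most $W_l^{kp}$ and $|\xi|\le kp/R$. If $C_1>kp$, such a character is trivial on the diagonal only when it is trivial. Hence
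\begin{equation}\label{sample}
\E_xZ(x,x)^q=\E_{u,a}Z(u,a)^q.
\end{equation}
In particular $\|F_i\|_p\lesssim l^C$.

Fix an even $q$ which exceeds the exponent $C$ in Theorem \ref{jump} by at least $2$. We claim that for any family $\mathcal I$ of disjoint intervals $(n,n']$ with endpoints in $\mathcal N_l$,
\begin{equation}\label{RM}
\E_{u,a}\Big(\max_{n\in\mathcal N_l}|Z_n|^q+\sum_{(n,n']\in\mathcal I}|Z_{n'}-Z_n|^q\Big)\lesssim2^{-cl}.
\end{equation}

Suppose first that the $F_i$ are arbitrary real $1$-bounded functions. For each fixed $(a,r)$, apply Theorem \ref{jump} with $\tau=2^{-10l}$ and $\epsilon=2^{-i}$, $1\le i\le2l$. The sum over $\mathcal I$ of the $(q-1)$st powers of the increments of $\cM_n$ is then $O(l^C)$ outside a set of measure $2l\tau$. It is always $O(4^l)$, so its $L^2$ norm is $O(l^C)$. By convexity the same bound holds for $\sum_{\mathcal I}|Z_{n'}-Z_n|^{q-1}$. Bound the remaining factor by $2\max_n|Z_n|$, and use the Cauchy--Schwarz inequality and \eqref{star}. This gives \eqref{RM} in the bounded case.

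For our functions, truncate $F_i$ at height $2^{\epsilon_2l}$. The truncated functions lose a factor $2^{kq\epsilon_2l}$ in \eqref{RM}, which is harmless when $\epsilon_2$ is small. If $p$ is large, the tails have $L^{kq}$ norm $O(2^{-10l})$. They then change each $Z_n$ by $O(2^{-9l})$ in $L^q$. This proves \eqref{RM}.

By the Rademacher--Menshov decomposition, $\max_{\mathcal N_l}|Z_n|$ is at most the modulus of the first term plus $O(l)$ expressions $(\sum_{\mathcal I}|Z_{n'}-Z_n|^q)^{1/q}$. Each of these transfers to the diagonal by \eqref{sample}. So \eqref{goal} follows from \eqref{RM}, and \eqref{smallsc} is proved. The constants were chosen in the order $\epsilon_1$, $C_2$, $q$, $\epsilon_2$, $p$, $C_1$.

\step5 \emph{Convergence.} Now let $f_i:X\to[-1,1]$. Define $B_n^l(x)$ by applying the model operator to the sequences $(f_i(T^yx))_{y\in\Z}$ and evaluating at $0$. The operators commute with translations and have rapidly decaying kernels. Calder\'on's transference argument therefore applies: we extend a long orbit segment periodically, and let $M\to\infty$ and then $n_1\to\infty$. So \eqref{large} and \eqref{smallsc} hold in $L^1(X)$.

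Fix $l$. Then $B_n^l(x)$ is the value at $u=0$ of a finite average, over $r$ modulo $W_l$, of sequences $\cM_n(u)$ with bounded inputs. Transferring Theorem \ref{jump} in the same way, we see that for almost every $x$ these sequences converge for almost every $u\in[0,W_l)$. They are Lipschitz in $u$, uniformly in $n$, so they also converge at $u=0$. Thus $B_n^l$ converges almost everywhere.

For $n\in\mathcal N_{l'}$ with $l'\ge l$, we have
\[
|A_{N_n}-B_n^l|\le|A_{N_n}-B_n^{l'}|+\sum_{l\le i<l'}|B_n^{i+1}-B_n^i|.
\]
By \eqref{large} and \eqref{smallsc}, it follows that $\|\limsup_n|A_{N_n}-B_n^l|\|_1\lesssim2^{-cl}$. Letting $l\to\infty$, we conclude that $A_{\lambda2^n}$ converges almost everywhere.

The limit is the $L^2$ limit of \cite{HK,L}, and so it does not depend on $\lambda$. Since $|A_N-A_{N'}|\lesssim(|N-N'|+1)/N$, letting $\lambda$ range over $\mathbb Q\cap[1,2]$ gives convergence along all $N$. Complex bounded functions follow by multilinearity.

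Finally let $f_i\in L^{p_i}$ with $\sum_i1/p_i<1$. Choose $s_i<p_i$ with $\sum_i1/s_i=1$. By H\"older's inequality,
\[
\sup_N|A_N(f_1,\ldots,f_k)|\le\prod_i\Big(\sup_N\frac1N\sum_{t\le N}|f_i|^{s_i}\circ T^{P_i(t)}\Big)^{1/s_i}.
\]
By Bourgain's maximal inequality \cite{B1}, the $i$th factor has $L^{p_i}$ norm $O(\|f_i\|_{p_i})$. Approximation by bounded functions completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{Be} V. Bergelson, \emph{Ergodic Ramsey theory---an update}, in Ergodic theory of $\Z^d$ actions, LMS Lecture Note Ser. 228 (1996).
\bibitem{BL} V. Bergelson, A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).
\bibitem{B1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{B2} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).
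\bibitem{CDR} M. Christ, P. Durcik, J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).
\bibitem{DL} J.-M. Derrien, E. Lesigne, \emph{Un th\'eor\`eme ergodique polynomial ponctuel pour les endomorphismes exacts et les K-syst\`emes}, Ann. Inst. H. Poincar\'e Probab. Statist. 32 (1996).
\bibitem{FK} N. Frantzikinakis, B. Kra, \emph{Polynomial averages converge to the product of integrals}, Israel J. Math. 148 (2005).
\bibitem{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{HK} B. Host, B. Kra, \emph{Convergence of polynomial ergodic averages}, Israel J. Math. 149 (2005).
\bibitem{HSY} W. Huang, S. Shao, X. Ye, \emph{Pointwise convergence of multiple ergodic averages and strictly ergodic models}, J. Anal. Math. 139 (2019).
\bibitem{IW} A. Ionescu, S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006).
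\bibitem{KT} J. Katz, L. Trevisan, \emph{On the efficiency of local decoding procedures for error-correcting codes}, STOC 2000.
\bibitem{K5} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, Ann. of Math.; arXiv:2411.09478.
\bibitem{KMPW} B. Krause, M. Mirek, S. Peluse, J. Wright, \emph{Polynomial progressions in topological fields}, Forum Math. Sigma 12 (2024).
\bibitem{KMT} B. Krause, M. Mirek, T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).
\bibitem{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.
\bibitem{Ku} B. Kuca, \emph{Joint ergodicity -- 40 years on}, arXiv:2603.18974.
\bibitem{L} A. Leibman, \emph{Convergence of multiple ergodic averages along polynomials of several variables}, Israel J. Math. 146 (2005).
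\bibitem{M} M. Mirek, \emph{The circle method and pointwise ergodic theorems}, arXiv:2602.11344.
\bibitem{O} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint (2026), github.com/openai/math.
\bibitem{P} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020).
\bibitem{PP} S. Peluse, S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).
\bibitem{PPS} S. Peluse, S. Prendiville, X. Shao, \emph{Bounds in a popular multidimensional nonlinear Roth theorem}, J. London Math. Soc. 110 (2024).
\bibitem{SW} E. M. Stein, S. Wainger, \emph{Discrete analogues in harmonic analysis I: $\ell^2$ estimates for singular Radon transforms}, Amer. J. Math. 121 (1999).
\end{thebibliography}
\end{document}
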